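\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[numbers]{natbib}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\def\O{\mathcal{O}}
\def\Q{\mathcal{Q}}
\def\OPT{\mathrm{opt}}
\DeclareMathOperator{\last}{last}

\title{Constant-Factor Approximations for the $(k,2)$-Subgraph Problem and Directed Orienteering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $(k,2)$-subgraph problem asks for a minimum-cost $2$-edge-connected subgraph with at least $k$ vertices.
For general edge costs, the best known approximation ratio has been $\O(\log n\log k)$.
We give a randomized polynomial-time $\O(1)$-approximation.
Its main ingredient is a rounding theorem that turns a solution of a cut relaxation into a random $2$-edge-connected subgraph, preserving the cost and the coverage of every vertex up to constant factors.
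We first use a local search for profitable subgraphs as a separation routine, so that vertices with different fractional values pay for disjoint parts of the solution.
We then connect vertices of equal value using a connectivity threshold and Gomory--Hu regions, following the local-to-global framework of Zhao and Xiao.
The rounding theorem also holds for closed walks in directed graphs.
It yields $\O(1)$-approximations for the asymmetric $k$-tour problem and for directed orienteering.
To the best of our knowledge, no constant ratio was known for any of these three problems.
\end{abstract}

\section{Introduction}\label{sec:introduction}
A planner often has to serve a given number of locations and may choose which ones.
If a single connection to each location suffices, the cheapest network is a tree, and the problem has good approximation algorithms.
Many applications need a second connection as well.
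A communication network may have to survive the loss of a link, and a vehicle on one-way streets must be able to return to its garage.

The second connection changes which locations are worth serving together.
A group of locations may be joined by a cheap tree while every second route to them is expensive.
Conversely, one long cycle may provide the second route for many distant groups at once.
We develop a rounding framework that accounts for both effects and loses only a constant factor.

\subsection{Quota Problems with Two Connections}\label{sec:intro-definitions}
Let $G=(V,E)$ be a graph on $n$ vertices with nonnegative rational edge costs $c(e)$.
If $G$ is undirected, a \emph{piece} is a $2$-edge-connected subgraph of $G$; a single vertex counts as a piece.
No edge may be duplicated, and the costs need not satisfy the triangle inequality.
If $G$ is directed, a piece is a closed walk, and each traversal of an arc is paid for.

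Given a root $r$, terminals $T\subseteq V\setminus\{r\}$, and an integer $k$, the \emph{$k$-piece problem} asks for a minimum-cost piece that contains $r$ and at least $k$ terminals.
An unrooted instance is solved by trying every terminal as the root.
The undirected version contains the $(k,2)$-subgraph problem, in which every vertex is a terminal.
The directed version is the asymmetric $k$-tour problem.

\subsection{Applications and Related Work}\label{sec:related}
\paragraph{Quota Trees.}
The problem of finding a cheapest tree with $k$ vertices admits a $2$-approximation~\cite{Garg05}.
The packing theorem of Bang-Jensen, Frank, and Jackson~\cite{BFJ95} rounds its cut relaxation to a random tree that preserves the coverage of each vertex.
Our rounding theorem is an approximate counterpart for pieces.

\paragraph{The $(k,2)$-Subgraph Problem.}
Lau, Naor, Salavatipour, and Singh~\cite{LNSS09} introduced the problem of finding a cheapest $\lambda$-edge-connected subgraph with at least $k$ vertices.
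They related the case of large $\lambda$ to densest $k$-subgraph and obtained an $\O(\log n\log k)$-approximation for $\lambda=2$.
Chekuri and Korula~\cite{CK08} obtained the same ratio for the more general $2$-vertex-connected version, using dense cycles, and left its improvement open.
Gupta, Krishnaswamy, and Ravi~\cite{GKR10} gave another polylogarithmic approximation through tree embeddings.
For complete graphs with metric costs, Safari and Salavatipour~\cite{SS11} obtained a constant ratio.

\paragraph{Directed Orienteering and $k$-Tours.}
In directed orienteering, we seek an $s$--$t$ walk of cost at most a given budget that visits as many terminals as possible.
The undirected version has constant-factor approximations~\cite{BCK07,BBCM04,CKP12}.
For the directed version, Chekuri, Korula, and P\'al~\cite{CKP12} and Nagarajan and Ravi~\cite{NR11} gave polylogarithmic ratios.
The latter ratio becomes $\O(\log n)$ when combined with the constant integrality gap for the asymmetric traveling salesman problem (ATSP)~\cite{STV20,TV22}.
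Bateni and Chuzhoy~\cite{BC13} gave polylogarithmic ratios for the asymmetric $k$-tour problem.

\paragraph{Local-to-Global Rounding.}
Zhao and Xiao~\cite{ZX26} recently removed a logarithmic factor for multiroot forest problems.
They connect vertices whose fractional connectivity exceeds a threshold, and treat the remaining classes in Gomory--Hu regions with small boundary.
They charge each comparison edge at most once, and run the construction inside the ellipsoid method.
Their solutions are forests, and their applications rely on an existing approximation for the single-root problem.
For pieces, a constant ratio for the single-root problem is exactly what was missing.

\subsection{Our Results}\label{sec:results}
All our algorithms are randomized and run in polynomial time; the stated ratios hold with high probability.
We first prove a rounding theorem for a cut relaxation of the $k$-piece problem (Theorem~\ref{thm:rounding}).
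We then derive an $\O(1)$-approximation for the $(k,2)$-subgraph problem with arbitrary nonnegative costs and for the asymmetric $k$-tour problem (Theorem~\ref{thm:quota}).
Finally, we obtain an $\O(1)$-approximation for directed orienteering (Theorem~\ref{thm:orienteering}).

The constants are large, and we have not tried to reduce them.
Our proof does not cover the $2$-vertex-connected version, because it joins pieces at a single vertex.

\subsection{Overview of Our Approach}\label{sec:overview}
The relaxation assigns a value $y_v$ to each terminal, and we group terminals of similar value into levels.
One level can be rounded by a known algorithm.
However, each level may need the entire fractional solution, so rounding the levels separately loses a logarithmic factor.

We therefore first replace the fractional solution by a weighted family of pieces.
Each terminal $v$ lies in pieces of total weight $y_v$ that also contain a later vertex, in an order sorted by level.
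The dual of this covering problem is local: given profits, find one piece that costs less than the profit of its terminals other than the last.
We show that either such a piece can be found or the total profit can be charged to the fractional solution.
Each piece of the family is then assigned to the level of its last vertex, so different levels have disjoint budgets.

Within a level, some terminals are already well attached to higher levels; we call them depots.
To connect the other terminals to depots in an undirected graph, we use the threshold and the regions of Zhao and Xiao~\cite{ZX26}.
In a directed graph, we use an ATSP algorithm instead.
Finally, we sample pieces from the root downward.

Section~\ref{sec:prelim} introduces the relaxation and states the rounding theorem.
Section~\ref{sec:framework} proves it, and Section~\ref{sec:applications} derives the approximation algorithms.

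\section{Preliminaries}\label{sec:prelim}
We treat undirected and directed graphs together and refer to arcs as edges.
Let $\delta(S)$ be the set of edges with exactly one end in $S$, in either direction, and let $\delta^+(S)$ be the set of arcs leaving $S$.
For a vector $z$ and a set $F$, we write $z(F)=\sum_{e\in F}z_e$.
A set \emph{splits} $L$ if it contains some but not all vertices of $L$.
The cost of a family of pieces with weights $\nu_Q$ is $\sum_Q\nu_Qc(Q)$.

\subsection{Pieces and Shortcuts}\label{sec:pieces}
Two pieces with a common vertex can be merged into one piece at no extra cost.
Let $\rho(u,v)$ be the minimum cost of a piece containing $u$ and $v$.
It is the cost of two edge-disjoint $u$--$v$ paths in the undirected case and of a round trip in the directed case, so it is computable in polynomial time.
We discard all vertices $v$ with $\rho(r,v)=\infty$.

A \emph{shortcut} from $u$ to $v$ is an artificial edge of cost $\rho(u,v)$.
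Every shortcut we add is a new edge, even if it is parallel to an earlier one.
A \emph{circuit} is a closed walk that may use shortcuts and, in the undirected case, uses no edge twice.

\begin{lemma}\label{lem:expand}
A circuit $W$ can be converted into a piece of cost at most $c(W)$ that contains all its vertices.
In particular, $c(W)\geq\rho(u,v)$ for all vertices $u,v$ of $W$.
\end{lemma}
\begin{proof}
In the directed case, replace each shortcut by a shortest path.
In the undirected case, replace it by a cheapest piece containing its ends.
A cut crossed by one of these pieces contains two edges.
Every other cut that splits the resulting subgraph is crossed by $W$ and by none of its shortcuts, so it contains two distinct original edges of $W$.
\end{proof}

We use the following known results.

\begin{fact}[\cite{Sey81,You83}]\label{fact:orientation}
Every undirected piece has a nowhere-zero $6$-flow, which can be found in polynomial time.
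Equivalently, it has a closed walk that traverses each of its edges between one and five times, always in the same direction.
\end{fact}

\begin{fact}[\cite{Jain01}]\label{fact:jain}
Let $G$ be undirected, and suppose that disjoint vertex classes are given.
Let $z\in[0,1]^E$ satisfy $z(\delta(S))\geq2$ whenever $S$ splits a class.
In polynomial time, we can find an edge set of cost at most $2c^\top z$ in which each class lies in one $2$-edge-connected component.
\end{fact}

\begin{fact}[\cite{TV22}]\label{fact:atsp}
Let $G$ be directed, let $L\subseteq V$, and let $z\geq0$ be a circulation with $z(\delta^+(S))\geq1$ whenever $S$ splits $L$.
In polynomial time, we can find a closed walk through $L$ of cost at most $23c^\top z$.
\end{fact}
Fact~\ref{fact:atsp} is the $(22+\varepsilon)$-approximation for ATSP relative to its cut relaxation, applied to the shortest-path metric on $L$.
The relaxation of that instance has value at most $c^\top z$, since the vertices outside $L$ can be split off without reducing the connectivities within $L$~\cite{Fra89,Jac88}.

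\subsection{The Relaxation}\label{sec:relaxation}
Let $\mathcal{C}$ be the cone generated by the incidence vectors of the cycles of $G$.
In the directed case, $\mathcal{C}$ is the cone of nonnegative circulations.
In the undirected case, a theorem of Seymour~\cite{Sey79} states that $x\geq0$ belongs to $\mathcal{C}$ if and only if
\begin{equation}\label{eq:cone}
x_e\leq x(\delta(S)\setminus\{e\})\qquad\text{for all }S\subseteq V\text{ and }e\in\delta(S).
\end{equation}
These constraints can be separated by minimum-cut computations.
Hence, a vector in $\mathcal{C}$ can be decomposed into polynomially many weighted cycles in polynomial time~\cite{GLS88}.

We call $(x,y)$ a \emph{fractional piece} if $x\in\mathcal{C}$, $y\in[0,1]^T$, and
\begin{equation}\label{eq:cut}
x(\delta(S))\geq2y_v\qquad\text{for all }S\subseteq V\setminus\{r\}\text{ and }v\in S\cap T.
\end{equation}
A piece $Q$ containing $r$ gives a fractional piece with $y_v=1$ on its terminals and $c^\top x\leq5c(Q)$.
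Indeed, let $x$ count the traversals of $Q$ itself in the directed case, and of the walk from Fact~\ref{fact:orientation} in the undirected case.

\subsection{The Rounding Theorem}\label{sec:theorem}
\begin{theorem}\label{thm:rounding}
There is an absolute constant $C$ with the following property.
Given a fractional piece $(x,y)$, we can sample in polynomial time a piece that contains $r$, has expected cost at most $Cc^\top x$, and contains each terminal $v$ with probability at least $y_v/8$.
\end{theorem}

\section{The Rounding Framework}\label{sec:framework}
We now prove Theorem~\ref{thm:rounding}.
If $c^\top x=0$, the component of $r$ in the support of $x$ gives the required piece, so assume $c^\top x>0$.
We remove from $T$ all terminals with $y_v=0$.
We round every other $y_v$ down to a number in $\{1/4,1/16,1/64,\dots\}$, losing a factor of at most four.
From now on, $y$ denotes the rounded vector, and it suffices to cover $v$ with probability $y_v/2$.

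A \emph{level} is a maximal set of terminals with equal $y$-value.
Fix a linear order of $T\cup\{r\}$ in which $y$ is nondecreasing and $r$ comes last.
For a piece $Q$ that meets $T\cup\{r\}$, let $\last(Q)$ be its last vertex in this order, and let
\[
N(Q)=(V(Q)\cap T)\setminus\{\last(Q)\}.
\]
Algorithm~\ref{alg:round} lists the steps of the construction.

\begin{algorithm}[!t]
\small
\caption{Rounding a fractional piece}\label{alg:round}
\textbf{Input:} A fractional piece $(x,y)$ with rounded values $y$.\\
\textbf{Output:} A random piece containing $r$.
\begin{algorithmic}[1]
\State Compute weighted pieces such that each terminal $v$ belongs to $N(Q)$ with weight at least $y_v$ (Lemma~\ref{lem:cover}).
\For{each level $L$}
\State Let $R\subseteq L$ consist of the terminals that receive weight at least $y_v/2$ from pieces with $\last(Q)\notin L$.
\State Use the pieces with $\last(Q)\in L$ to connect $L\setminus R$ to $R$ (Lemma~\ref{lem:depots}).
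\EndFor
\State Sample the resulting pieces as in Section~\ref{sec:sampling}, and \Return the union of those bought.
\end{algorithmic}
\end{algorithm}

\subsection{A Cheap Circuit to a Set}\label{sec:escape}
We first show that fractional connectivity to a set yields a cheap circuit to one of its vertices.
In the undirected case, a cheap pair of paths to the set is not enough, because both paths must end at the same vertex.
The proof uses the reduced lengths and the subtree structure of Suurballe and Tarjan~\cite{ST84}.

\begin{lemma}\label{lem:escape}
Consider a multigraph with lengths $\ell\geq0$, and let $z$ be a nonnegative combination of its circuits.
Let $v$ be a vertex and $Y$ a vertex set with $v\notin Y$.
Suppose that $z(\delta(S))\geq\eta>0$ whenever $v\in S$ and $S\cap Y=\emptyset$.
Then, for some $w\in Y$, there is a circuit of length at most $6\ell^\top z/\eta$ that consists of a $v$--$w$ path and a $w$--$v$ path.
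It can be found in polynomial time.
\end{lemma}
\begin{proof}
We can compute a shortest such circuit for every $w$, so we only need to prove existence.

In the directed case, $z$ is a circulation and contains a flow $f$ of value $\eta/2$ from $v$ to $Y$.
Let $g(w)$ be the amount delivered to $w$.
The flow $z-f$ returns $g(w)$ units from each $w$ to $v$.
Thus, the average length of a shortest round trip, weighted by $g$, is at most $2\ell^\top z/\eta$.

In the undirected case, restrict the graph to the component of $v$ in the support of $z$, which is $2$-edge-connected.
There is a flow of value $\eta$ from $v$ to $Y$ within the capacities $z$.
Let $g(w)$ be the amount delivered to $w$, and let $d(w)$ be the distance from $v$ to $w$.
Then
\begin{equation}\label{eq:flow}
\sum_wg(w)d(w)\leq\ell^\top z,\qquad z(\delta(X))\geq g(X)\quad\text{whenever }v\notin X.
\end{equation}
Replace each edge $ab$ by two arcs, and give the arc $(a,b)$ the reduced length $\ell'(a,b)=\ell(ab)+d(a)-d(b)\geq0$.
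Fix a shortest-path tree rooted at $v$.
Its path $P_w$ from $v$ to $w$ has reduced length zero.
Let $\psi(w)$ be the minimum reduced length of two arc-disjoint $v$--$w$ paths, with $\psi(v)=0$.
Canceling opposite arcs gives two edge-disjoint $v$--$w$ paths of total length at most $\psi(w)+2d(w)$.

We claim that if an arc $(a,b)$ is not on $P_b$ and $p$ lies on the tree path between $a$ and $b$, then
\begin{equation}\label{eq:psi}
\psi(b)\leq\psi(p)+\ell'(a,b).
\end{equation}
Take the union of $P_a$, $P_b$, the arc $(a,b)$, and two paths attaining $\psi(p)$.
Its reduced length is at most the right-hand side.
An arc separating $b$ from $v$ in this union must lie on both $P_a$ and $P_b$, and hence above the lowest common ancestor of $a$ and $b$.
One of the two paths to $p$ avoids that arc.
From $p$, we can descend to $b$, or descend to $a$ and use $(a,b)$.
Thus, no such arc exists, and Menger's theorem proves \eqref{eq:psi}.

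For $t\geq0$, consider a component $X$ of the forest that the tree induces on $\{w:\psi(w)>t\}$.
Let $e_X$ be the tree edge joining $X$ to its parent.
Since $z$ is a combination of circuits, $e_X$ carries at most half of $z(\delta(X))$.
By \eqref{eq:flow}, the other edges of $\delta(X)$ carry at least $g(X)/2$.
Let $ab$ be one of them, with $b\in X$.
The arc $(a,b)$ is not on $P_b$, and the tree path between $a$ and $b$ contains a vertex $p$ with $\psi(p)\leq t$.
By \eqref{eq:psi}, we have $\psi(b)-\ell'(a,b)\leq t<\psi(b)$.
Hence, the values of $t$ for which $(a,b)$ arises in this way have measure at most $\ell'(a,b)$.
Integrating over $t$ gives
\[
\frac12\sum_wg(w)\psi(w)\leq\sum_{ab}z_{ab}\bigl(\ell'(a,b)+\ell'(b,a)\bigr)=2\ell^\top z.
\]
Together with \eqref{eq:flow}, this gives $\sum_wg(w)(\psi(w)+2d(w))\leq6\ell^\top z$.
The lemma follows because $g(Y)=\eta$.
\end{proof}

\subsection{The Local Problem}\label{sec:local}
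Given profits $\pi\in\mathbb{Q}_{\geq0}^T$, we call a piece $Q$ \emph{profitable} if $c(Q)<\pi(N(Q))$.
It need not contain the root.
We recognize profitable pieces by the following test.
\begin{quote}
$(\ast)$ Suppose that a circuit $W$ contains a set $A$ of terminals and a terminal $u\notin A$ whose profit is at least that of every terminal in $A$.
If $c(W)<\pi(A)$, then the piece $Q$ obtained from $W$ by Lemma~\ref{lem:expand} is profitable.
\end{quote}
The test is valid because $N(Q)$ omits at most one vertex of $A\cup\{u\}$.

\begin{lemma}\label{lem:local}
Let $\kappa=1536$.
If $\pi^\top y\geq\kappa c^\top x$, we can find a profitable piece in polynomial time.
\end{lemma}
\begin{proof}
We describe a procedure and show that $\pi^\top y<\kappa c^\top x$ if it finds no profitable piece.
For each terminal $v$ with $\pi_v>0$, let $a_v=\pi_v/32$ and define
\[
B_v=\{w:\rho(v,w)\leq a_v\},\qquad B_v^+=\{w:\rho(v,w)\leq4a_v\}.
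\]
If $r\in B_v^+$, a cheapest piece containing $r$ and $v$ is profitable.
We may therefore assume that $r\notin B_v^+$ for all $v$.

We scan these terminals in nondecreasing order of $a_v$.
An original edge is \emph{owned} by the first scanned terminal $v$ for which $B_v^+$ contains both its ends, if there is one.
Let $C_v$ be the sum of $c(e)x_e$ over the edges owned by $v$.
Each edge has at most one owner, so
\begin{equation}\label{eq:owners}
\sum_vC_v\leq c^\top x.
\end{equation}

We maintain a weighted family of circuits in which each original edge $e$ has total weight $x_e$.
Initially, it is a cycle decomposition of $x$.
During the scan, some terminals will be marked on circuits that contain them.

Suppose that $v$ is scanned next.
On a circuit not contained in $B_v^+$, a \emph{pass} is a maximal subwalk inside $B_v^+$ that contains a vertex of $B_v$.
Let $m_v$ be the total number of passes, each counted with the weight of its circuit.
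We call $v$ \emph{long} if $m_v\geq y_v/24$, and \emph{short} otherwise.

\paragraph{Long terminals.}
Choose circuits whose passes have total weight exactly $y_v/24$, dividing one circuit into two weighted copies if necessary.
On a chosen circuit with $h$ passes, take a vertex of $B_v$ from each pass, and call these vertices $p_1,\dots,p_h$ in cyclic order.
Replace the circuit by $h$ circuits of the same weight.
The $i$th consists of a shortcut from $v$ to $p_i$, the part of the old circuit from $p_i$ to $p_{i+1}$, and a shortcut from $p_{i+1}$ to $v$, where $p_{h+1}=p_1$.
For $h=1$, the middle part is the whole old circuit.
Mark $v$ on each new circuit, and move each old mark to one new circuit containing its terminal.

The cost of the family increases by at most $2a_vy_v/24$.
Each new circuit contains $v$ and a vertex outside $B_v^+$, so it costs more than $4a_v$ by Lemma~\ref{lem:expand}.

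\paragraph{Short terminals.}
We leave the family unchanged.
We show that
\begin{equation}\label{eq:short}
C_v\geq a_vy_v/24,
\end{equation}
or else find a profitable piece.
Suppose that \eqref{eq:short} fails.

Form a multigraph on $B_v^+$ from the circuits contained in $B_v^+$ and the passes.
Close each pass into a circuit by an auxiliary edge from its last vertex to its first.
Let $z$ be the weighted sum of these circuits.
Call a nonauxiliary edge \emph{free} if both its ends lie in $B_u^+$ for some terminal $u$ scanned before $v$.
All existing shortcuts are free, and every nonauxiliary edge that is not free is owned by $v$.
Give length zero to free edges, length $a_v$ to auxiliary edges, and length $c(e)$ to the remaining edges.
Then
\[
\ell^\top z\leq C_v+a_vm_v<a_vy_v/12.
\]

Let $v\in S\subseteq B_v$.
An occurrence of an original edge of $\delta(S)$ is omitted from $z$ only if it immediately precedes or follows a pass.
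By \eqref{eq:cut}, we have $z(\delta(S))\geq2y_v-2m_v\geq y_v$.
Apply Lemma~\ref{lem:escape} with $Y=B_v^+\setminus B_v$ and $\eta=y_v$.
It gives a circuit of length less than $a_v/2$, consisting of two paths between $v$ and some $w\notin B_v$.
This circuit uses no auxiliary edge.

Traverse each of the two paths.
On reaching a free edge, choose an earlier terminal $u$ for which $B_u^+$ contains both its ends.
Jump from the current vertex to the last vertex of the path in $B_u^+$, using two new shortcuts through $u$.
This jump costs at most $8a_u$, and the same terminal is not chosen again on this path.
Let $A$ be the set of chosen terminals and $W$ the resulting circuit.
Since $W$ contains $v$ and $w$,
\[
a_v<c(W)<a_v/2+16a(A).
\]
Thus, $a_v/2<16a(A)$, and $c(W)<32a(A)=\pi(A)$.
All terminals in $A$ were scanned before $v$, so $(\ast)$ gives a profitable piece.

\paragraph{The final family.}
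After the scan, consider a circuit $W$ with a nonempty set $M$ of marks, and let $u$ be its most recent mark.
The circuit has not changed since $u$ was scanned, so $a_u<c(W)/4$.
We apply $(\ast)$ to $M\setminus\{u\}$ and $u$.
If the test fails, then $a(M\setminus\{u\})\leq c(W)/32$, and hence $a(M)\leq9c(W)/32$.

Suppose that the test fails for every circuit, and let $\Lambda=\sum_{v\text{ long}}a_vy_v/24$.
The marks of a long terminal $v$ have total weight $y_v/24$, and the final family costs at most $c^\top x+2\Lambda$.
Therefore,
\[
\Lambda\leq\frac{9}{32}\bigl(c^\top x+2\Lambda\bigr),
\]
which implies $\Lambda<c^\top x$.
For the short terminals, \eqref{eq:owners} and \eqref{eq:short} give $\sum a_vy_v\leq24c^\top x$.
Summing over both types, we obtain $\pi^\top y=32\sum_va_vy_v<32\cdot48\,c^\top x=\kappa c^\top x$.

It remains to bound the running time.
The maximum number of edges in a circuit increases by at most two in each step.
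After each step, we replace the weights by a minimum-cost basic solution that preserves the total weight of each original edge and of the marks of each terminal.
This keeps at most $|E|+n$ circuits, with weights of polynomial size, and preserves every property used above.
\end{proof}

\subsection{Separation and a Family of Pieces}\label{sec:cover}
We now use the local procedure inside the ellipsoid method, as in the decomposition technique of Carr and Vempala~\cite{CV02}.

\begin{lemma}\label{lem:cover}
In polynomial time, we can find pieces with weights $\nu_Q\geq0$ and total cost at most $\kappa c^\top x$ such that
\begin{equation}\label{eq:cover}
\sum_{Q:\,v\in N(Q)}\nu_Q\geq y_v\qquad\text{for all }v\in T.
\end{equation}
\end{lemma}
\begin{proof}
Consider the system
\[
\pi\geq0,\qquad\pi^\top y\geq\kappa c^\top x,\qquad\pi(N(Q))\leq c(Q)\quad\text{for every piece }Q.
\]
If $\pi$ satisfies the first two conditions, Lemma~\ref{lem:local} finds a violated piece constraint of polynomial size.
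The ellipsoid method therefore proves infeasibility after generating polynomially many pieces~\cite{GLS88}.
Subject to $\pi\geq0$ and the constraints of these pieces, the maximum of $\pi^\top y$ is less than $\kappa c^\top x$.
An optimal solution of the dual of this restricted program gives the weights.
\end{proof}

\subsection{Connecting One Level to Its Depots}\label{sec:depots}
The family from Lemma~\ref{lem:cover} may contain long chains of dependencies within a level.
The next lemma replaces them by direct connections.
Its undirected case follows the region argument of Zhao and Xiao~\cite{ZX26}.

\begin{lemma}\label{lem:depots}
Let $L$ be a linearly ordered set of vertices, and call the vertices of a subset $R\subseteq L$ depots.
Suppose that we are given weighted pieces of total cost $P$.
Suppose also that each $v\in L\setminus R$ lies in pieces of total weight at least one that contain a later vertex of $L$.
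In polynomial time, we can find weighted pieces of total cost at most $46P$, each containing a depot, such that every $v\in L\setminus R$ lies in pieces of total weight at least one.
\end{lemma}
\begin{proof}
Let $\nu$ denote the given weights.
The last vertex of $L$ must be a depot.

\paragraph{Undirected graphs.}
For $S\subseteq L$, let $f(S)$ be the total weight of the pieces $Q$ for which $S$ splits $V(Q)\cap L$.
This is a hypergraph cut function, so it is symmetric and submodular, and we can compute a Gomory--Hu tree for it~\cite{GR95}.
Each tree edge has weight equal to the $f$-value of the cut it induces, and that cut has minimum value among those separating its ends.
Contract the tree edges of weight greater than $1/2$, and call the resulting vertex sets classes.
Root the contracted tree arbitrarily.
For a class $K$, let the region $S_K$ be the union of the classes in its subtree.
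Then $f(S_K)\leq1/2$, whereas every set splitting a class has $f$-value greater than $1/2$.

We first connect each class.
Let $z_e=\min\{1,2\sum_{Q\ni e}\nu_Q\}$.
If $S\subseteq V$ splits a class, we can choose pieces crossing $S$ with total weight exactly $1/2$, reducing one weight if necessary.
Each has at least two edges in $\delta(S)$, and their contribution to $z$ is not affected by the truncation.
Thus, $z(\delta(S))\geq2$.
By Fact~\ref{fact:jain}, we can make every class $2$-edge-connected at total cost at most $4P$.

Next consider a class $K$ without a depot, and let $v$ be its last vertex.
Pieces of total weight at least one contain $v$ and a vertex of $L\setminus K$.
Let $\Q_K$ consist of those among them whose vertices in $L$ all belong to $S_K$.
Since $f(S_K)\leq1/2$, the family $\Q_K$ has weight at least $1/2$.
We buy its cheapest member, at cost at most $2\sum_{Q\in\Q_K}\nu_Qc(Q)$.
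This joins $K$ to a proper descendant class.
By induction from the leaves, every class becomes $2$-edge-connected to a depot.

If $Q\in\Q_K$, then $K$ is the unique highest class that $Q$ meets.
Hence, the families $\Q_K$ are disjoint even though their regions may be nested.
These purchases cost at most $2P$ in total.
We return the $2$-edge-connected components of the selected edges that meet $L$, each with weight one.
Their total cost is at most $6P$.

\paragraph{Directed graphs.}
The weighted sum of the given pieces is a circulation $z$ of cost $P$.
If $S$ meets $L$ and avoids $R$, the last vertex of $S\cap L$ shows that $z(\delta^+(S))\geq1$.
Contract $R$ to one vertex.
For every nonnegative cost vector, Fact~\ref{fact:atsp} finds a closed walk through this vertex and $L\setminus R$ that costs at most $23$ times as much as $z$.
By the theorem of Carr and Vempala~\cite{CV02}, we can therefore compute a convex combination of such walks whose average arc multiplicities are at most $23z$.
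Mark one occurrence of each vertex of $L\setminus R$ on each walk.

Cut these walks at the contracted vertex, obtaining weighted walks between depots in $G$.
The unused part of $23z$ is balanced outside $R$.
Decompose it into unmarked walks between depots and cycles avoiding $R$, and discard the cycles.
Viewed as arcs on $R$, all these walks form a circulation, because $23z$ is balanced at every depot.
We decompose this circulation into weighted cyclic sequences of walks.

For each sequence $P_1,\dots,P_m$, start with $W=P_1$ and append the remaining walks in order.
We maintain that no vertex is marked twice on $W$.
When $P_i$ is appended, suppose that some vertex is marked on both $W$ and $P_i$.
Choose such a vertex $v$ whose mark on $W$ is earliest.
Remove and output the closed subwalk between its two marks, with the weight of the sequence.
The subwalk takes all marks on it except the second mark of $v$.
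It contains the depot at which $P_i$ starts, and it has at most two marks of any vertex.
By the choice of $v$, the marks remaining on $W$ are distinct.
At the end, we also output $W$, which is closed and contains a depot.

The output walks cost at most $23P$ in total.
The marks of each vertex of $L\setminus R$ have total weight one, so that vertex lies in output walks of weight at least $1/2$.
Doubling all weights completes the proof.
\end{proof}

\subsection{Sampling the Pieces}\label{sec:sampling}
Take the family from Lemma~\ref{lem:cover}, and consider a level $L$ with common value $\lambda$.
Call $v\in L$ a depot if at least $\lambda/2$ of its weight in \eqref{eq:cover} comes from pieces with $\last(Q)\notin L$.
Every other terminal of $L$ receives weight at least $\lambda/2$ from pieces whose last vertex is a later terminal of $L$.
Apply Lemma~\ref{lem:depots} to the pieces with $\last(Q)\in L$, with their weights multiplied by $2/\lambda$.
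Multiply the output weights by $\lambda/2$.

We now form a family with weights $\omega_Q$, in which every member has a \emph{parent} $u(Q)\in V(Q)$.
It contains the pieces from Lemma~\ref{lem:cover}, with doubled weights and parent $\last(Q)$.
It also contains the output pieces for all levels, each with a depot of its level as parent.
Each original piece is used for at most one level, so
\begin{equation}\label{eq:total}
\sum_Q\omega_Qc(Q)\leq(2+46)\kappa c^\top x.
\end{equation}
Set $q_r=1$, set $q_v=y_v$ for a depot, and set $q_v=y_v/2$ for every other terminal.
Distinct levels differ by a factor of at least four, and $y_v\leq1/4$.
Consequently,
\begin{equation}\label{eq:parents}
\sum\bigl\{\omega_Q:v\in V(Q),\ q_{u(Q)}\geq2q_v\bigr\}\geq q_v\qquad\text{for all }v\in T.
\end{equation}

We sample from the root downward, as in the rounding of Garg, Konjevod, and Ravi~\cite{GKR00}.
To keep the probabilities exact, we use the acceptance rule familiar from online contention resolution~\cite{Ala14}.
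First, \emph{select} each member $Q$ independently with probability
\[
p_Q=\min\{1,2\omega_Q/q_{u(Q)}\}.
\]
For a terminal $v$, let $Q_1,\dots,Q_m$ be the members counted in \eqref{eq:parents} that have positive weight.
Write $u_i=u(Q_i)$, and order the members so that $q_{u_i}$ is nondecreasing.
Choose numbers $0\leq s_i\leq\omega_{Q_i}$ with sum $q_v$, and let $b_i=s_i/q_{u_i}$.
Then $\sum_ib_i\leq1/2$ and $2b_i\leq p_{Q_i}$.

The terminal $v$ examines these members in order and chooses at most one.
If it has not yet chosen and $Q_i$ is selected, it chooses $Q_i$ with probability
\[
\frac{b_i}{p_{Q_i}\bigl(1-\sum_{j<i}b_j\bigr)}\leq1,
\]
using its own independent coins.
By induction on $i$, it chooses $Q_i$ with probability exactly $b_i$.
We declare the root \emph{active}, and declare a terminal active if it chooses a member whose parent is active.
This is well defined because the parent has a larger $q$-value.
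We buy every selected member whose parent is active.

\begin{lemma}\label{lem:active}
Each $v\in T\cup\{r\}$ is active with probability exactly $q_v$.
\end{lemma}
\begin{proof}
We use induction in decreasing order of $q_v$; the claim holds for $r$.
Whether $v$ chooses $Q_i$ depends only on the coins of $v$ and the selection of members whose parents have $q$-value at most $q_{u_i}$.
Whether $u_i$ is active depends only on the coins of terminals with $q$-value at least $q_{u_i}$ and the selection of members whose parents have $q$-value at least $2q_{u_i}$.
These two events are independent.
Thus, $v$ is active with probability $\sum_ib_iq_{u_i}=\sum_is_i=q_v$.
\end{proof}

Every active terminal lies in a bought piece whose parent is active and has larger $q$-value.
Therefore, the bought pieces, together with $r$, merge into one piece containing all active vertices.
It contains $v$ with probability at least $q_v\geq y_v/2$.
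The selection of $Q$ is independent of the activity of its parent, so $Q$ is bought with probability $p_Qq_{u(Q)}\leq2\omega_Q$.
By \eqref{eq:total}, the expected cost is at most $96\kappa c^\top x$.
This proves Theorem~\ref{thm:rounding}.

\section{Applications}\label{sec:applications}
Theorem~\ref{thm:rounding} controls only the expected number of terminals.
We first show how to meet a quota with certainty, and then turn the result for tours into one for orienteering.

\subsection{The \texorpdfstring{$(k,2)$}{(k,2)}-Subgraph and Asymmetric \texorpdfstring{$k$}{k}-Tour Problems}\label{sec:quota}
\begin{theorem}\label{thm:quota}
The $k$-piece problem admits a randomized polynomial-time $\O(1)$-approximation in both undirected and directed graphs.
In particular, so do the $(k,2)$-subgraph problem and the asymmetric $k$-tour problem.
\end{theorem}
\begin{proof}
Let $\OPT$ be the optimum cost.
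By trying at most $n$ values, we may assume that we know the largest value $D$ of $\rho(r,v)$ over the terminals of an optimal piece.
Note that $D\leq\OPT$.
We find a fractional piece $(x,y)$ minimizing $c^\top x$ subject to $y(T)\geq k$ and $y_v=0$ whenever $\rho(r,v)>D$.
By Section~\ref{sec:relaxation}, $c^\top x\leq5\OPT$.
Let
\[
T_1=\{v:y_v\geq1/16\},\qquad T_0=\{v:0<y_v<1/16\}.
\]

We first find a piece of cost $\O(c^\top x)$ containing $T_1\cup\{r\}$.
In the directed case, apply Fact~\ref{fact:atsp} to $16x$.
In the undirected case, apply Fact~\ref{fact:jain} to $z_e=\min\{1,16x_e\}$.
If a cut splitting $T_1\cup\{r\}$ has no truncated edge, its $z$-value is at least two by \eqref{eq:cut}.
Otherwise, the truncated edge contributes one, and the other edges contribute at least one by \eqref{eq:cone}.

Let $k'=k-|T_1|$.
If $k'\leq0$, we are done, so assume $k'\geq1$.
Then $y(T_0)\geq k'$.
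Apply Theorem~\ref{thm:rounding} to $(16x,16y)$ with terminal set $T_0$.
Let $Q$ be the sampled piece, let $X=|V(Q)\cap T_0|$, and let $\Gamma=\mathbb{E}[c(Q)]=\O(\OPT)$.
We have $\mathbb{E}[X]\geq2k'$.
Call the sample good if $X\geq k'$ and $c(Q)\leq2\Gamma X/k'$.
Samples violating the first condition contribute at most $k'$ to $\mathbb{E}[X]$.
Those violating the second contribute at most $k'/2$.
Since $X\leq n$, a sample is good with probability at least $1/(2n)$.

Consider a sample with $X\geq k'$.
Traverse it by a closed walk of cost at most $5c(Q)$, using Fact~\ref{fact:orientation} in the undirected case.
List its terminals from $T_0$ in order of first visit, and form $\lfloor X/k'\rfloor$ disjoint groups of $k'$ consecutive terminals.
The subwalks from the first to the last terminal of each group do not overlap.
The cheapest one, say from $a$ to $b$, costs at most $10c(Q)k'/X$.
For a good sample, this is at most $20\Gamma$.

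We connect each of $a$ and $b$ to $r$ by a cheapest piece, at total cost at most $2D$.
In the directed case, this lets us close the subwalk through $r$.
In the undirected case, the union is connected, and a bridge could only lie on the subwalk.
Both $a$ and $b$ would be on the same side of that bridge as $r$, so the subwalk would traverse it in both directions.
This contradicts Fact~\ref{fact:orientation}.
In either case, we obtain a piece containing $r$ and at least $k'$ terminals of $T_0$.

Merging it with the piece for $T_1$ gives a feasible solution, of cost $\O(\OPT)$ when the sample is good.
We take $\O(n\log n)$ samples and return the cheapest feasible solution found.
If none is found, we return any piece containing all vertices.
\end{proof}

\subsection{Directed Orienteering}\label{sec:orienteering}
The following reduction through the excess of a path is due, in essence, to earlier work on orienteering~\cite{BCK07,BBCM04,CKP12,NR11}.
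We include it for completeness.

\begin{theorem}\label{thm:orienteering}
Directed orienteering admits a randomized polynomial-time $\O(1)$-approximation that respects the budget.
\end{theorem}
\begin{proof}
Scale the costs to integers, and let $d$ denote shortest-path distance.
The \emph{excess} of a $u$--$v$ walk is its cost minus $d(u,v)$.
Let the integer $\beta\geq1$ bound the ratio in Theorem~\ref{thm:quota}.

Suppose that some $u$--$v$ walk has excess $e$ and visits at least $h$ terminals.
On the vertices reachable from $u$, replace the cost of each arc $(a,b)$ by $c(a,b)+d(u,a)-d(u,b)\geq0$.
The new cost of a $u$--$v$ walk equals its excess.
Add a root $r$, an arc $(r,u)$ of cost $\Delta$, and an arc $(v,r)$ of cost zero.
If $e\geq1$, let $\Delta$ be a power of two in $[e,2e]$; if $e=0$, let $\Delta=1/(4\beta)$.
Theorem~\ref{thm:quota} gives a closed walk through $r$ with at least $h$ terminals and cost at most $2\beta\Delta$.
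Deleting $r$ leaves at most $2\beta$ walks from $u$ to $v$.
One of them visits at least $h/(2\beta)$ terminals.
Its excess is at most $4\beta e$; for $e=0$, this holds because the excess is an integer smaller than one.

Now let an optimal $s$--$t$ walk visit $N$ terminals, and set $m=4\beta$.
If $N<m$, a walk through one terminal suffices, and we can find one by shortest-path computations.
Otherwise, divide the optimal walk into $m$ consecutive subwalks, each visiting at least $h=\lfloor N/m\rfloor$ terminals.
Let their endpoints be $s=u_0,u_1,\dots,u_m=t$, and suppose that the $i$th has the smallest excess $e$.
Apply the preceding construction to $u_{i-1}$ and $u_i$, and add shortest paths from $s$ and to $t$.
The resulting walk costs at most
\[
\sum_{j=1}^{m}d(u_{j-1},u_j)+me,
\]
which is at most the cost of the optimal walk.
It visits at least $h/(2\beta)\geq N/(16\beta^2)$ terminals.
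We try all polynomially many choices of the two endpoints, $h$, and $\Delta$, and return the best walk that respects the budget.
\end{proof}

\end{document}
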